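\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{re}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title[Novikov's conjecture in dimension three]{Gradient flow, kneading complex, and Novikov's exponential growth conjecture in dimension three}
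\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Novikov's exponential growth conjecture on closed three-manifolds, for every Morse one-form and every gradient satisfying the transversality condition. The bound holds on the universal cover. The Dirichlet series of the incidence coefficients and the dynamical zeta function extend meromorphically to $\Re s>0$, and for the incidence coefficients this half-plane is optimal. The proof recovers the Novikov complex from the one-dimensional separatrices of the flow and their linking numbers.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
The boundary operator of the Novikov complex is a matrix of infinite series, and Novikov conjectured that these series converge. We prove this on three-manifolds by relating three objects attached to the gradient flow of a closed one-form:
\begin{itemize}
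\item the incidence coefficients, which count heteroclinic orbits;
\item the zeta function, which counts closed orbits;
\item the kneading complex, which records only the one-dimensional invariant manifolds of the zeros and the way they link.
\end{itemize}
The third has at most quadratic growth, and it determines the other two.

\subsection{Background}
Let $X$ be a connected closed smooth manifold and $\omega$ a closed $1$-form with nondegenerate zeros. Let $V$ be the negative gradient of $\omega$ for a smooth Riemannian metric. A zero $x$ has unstable and stable manifolds $W^u_x$, $W^s_x$, and index $\ind(x)=\dim W^u_x$. We call $V$ \emph{transverse} if $W^u_x$ and $W^s_y$ meet transversally for all zeros $x,y$.

Let $\pi$ be the deck group of the universal cover $\wt X$. A primitive $h$ of $\omega$ on $\wt X$ will be called the \emph{height}. The formula $\xi(g)=h(x)-h(gx)$ defines a homomorphism $\xi:\pi\to\bR$. Fix a lift of each zero, denoted by the same letter, and orient its unstable manifold. If $V$ is transverse and $\ind(p)=\ind(q)+1$, there are finitely many trajectories from $p$ to $gq$. Let $n_g(p,q)$ be their signed number. The \emph{incidence coefficients}
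\begin{align}
n(p,q)=\sum_{g\in\pi}n_g(p,q)\,g
\end{align}
are the entries of the boundary operator of the Novikov complex \cite{N81}.

The exponential growth conjecture asserts that there is $C>0$ with
\begin{align}\label{conj}
\Big|\sum_{\xi(g)=\lambda}n_g(p,q)\Big|\le Ce^{C\lambda}\qquad\text{for all }\lambda\ge0.
\end{align}
It was published for analytic forms by Novikov \cite[p.~229]{N93}, and a generic version was published by Arnold \cite[p.~83]{A90}. The statement for all transverse gradients appears in \cite[Section 1.4]{BH01}. The history is discussed in \cite{Pa99b}.

Pajitnov \cite{Pa98,Pa96} proved that the incidence coefficients of a $C^0$-generic gradient are rational functions. He also showed that their radius of convergence can be arbitrarily small \cite{Pa20}. Burghelea and Haller \cite{BH01,BH08} deduced \eqref{conj} from the hypothesis that the unstable manifolds have exponential volume growth. They verified this hypothesis on surfaces, and for a $C^0$-dense set of gradients in general. Under a stronger hypothesis they proved that the zeta function converges when closed orbits are grouped by homology class. They note that their argument does not reach free homotopy classes. To our knowledge, every published bound in dimension three or more requires a genericity assumption on $V$ beyond transversality, or an additional growth hypothesis.

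\subsection{The kneading complex}
Our use of a filtration resembles the treatment of Morse--Smale flows by Shen and Yu \cite{SY}. They never count the heteroclinic orbits between critical elements. They filter the manifold, let the long exact sequences of the filtration record those orbits, and fuse the pieces into a Milnor metric, of which the zeta function is a special case.

In a similar spirit, we consider the two-step filtration of the Novikov complex $N$ by the subcomplex $N'$ generated by the zeros of index at most $1$. Suppose that $\dim X=3$. Then $N'$ is described by unstable manifolds of dimension at most one, and $N/N'$ by stable manifolds of dimension at most one. The coefficients that are hard to estimate form the connecting map between these two pieces. We fuse the pieces with the cellular complex of $X$, and obtain the following.

\begin{prop}\label{propE}
If $\dim X=3$ and $V$ is transverse, there is an acyclic complex $(E,d)$ of finitely generated based free modules over the Novikov ring with two properties.
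\begin{enumerate}
\item Every entry $\sum a_gg$ of $d$ satisfies $\sum_{\xi(g)\le T}|a_g|\le C(1+T)^2$ for $T\ge0$.
\item For every chain contraction $\kappa$ of $E$, the coefficients $-n(p,q)$ with $\ind(p)=2$ and $\ind(q)=1$ are entries of $\kappa$.
\end{enumerate}
\end{prop}

The essential entries of $d$ are linking numbers of trajectories. They can be bounded because two trajectories turn around each other by a bounded angle as they pass a zero, however long they stay near it.

Several ingredients have precedents. Computing a zeta function from finitely many special orbits is the kneading theory of Milnor and Thurston \cite{MT88}, whence our terminology. Baillif \cite{Ba04} uses linking forms in a higher dimensional kneading theory. Bounds on the linking of two orbits in terms of elapsed time underlie the asymptotic invariants of Arnold \cite{A86} and Gambaudo--Ghys \cite{GG97}. For real valued Morse functions, the inverse of the incidence matrix enters the linking form built from a Heegaard diagram \cite{Le15}.

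\subsection{The main result of the paper}
No normal form is assumed near the zeros, and the periods of $\omega$ are arbitrary.

\begin{thm}\label{thm1}
Assume that $\dim X=3$ and that $V$ is transverse. There is $s_0>0$ such that, whenever $\ind(p)=\ind(q)+1$,
\begin{align}\label{eqmain}
\sum_{g\in\pi}|n_g(p,q)|\,e^{-s_0\xi(g)}<\infty.
\end{align}
In particular \eqref{conj} holds. For every unitary representation $\rho:\pi\to\mathrm U(r)$, the series $\sum_g n_g(p,q)\rho(g)e^{-s\xi(g)}$ extends meromorphically to $\Re s>0$.
\end{thm}

Suppose now that all closed orbits, iterates included, are nondegenerate. For a closed orbit $\gamma$, let $m(\gamma)$ be its multiplicity and $\e(\gamma)=\pm1$ the fixed point index of its return map. For a conjugacy class $c$ of $\pi$, set
\begin{align}\label{eta}
\eta_c=\sum_{\gamma\in c}\frac{\e(\gamma)}{m(\gamma)}.
\end{align}
This sum is finite, and $\xi(c)=-\int_\gamma\omega>0$ for $\gamma\in c$.

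\begin{thm}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, if the closed orbits are nondegenerate, then $\sum_c|\eta_c|e^{-s\xi(c)}<\infty$ for large real $s$. For every unitary $\rho$, the zeta function
\begin{align}
\zeta_\rho(s)=\exp\Big(\sum_c\eta_c\Tr[\rho(c)]\,e^{-s\xi(c)}\Big)
\end{align}
extends meromorphically to $\Re s>0$.
\end{thm}

If $\omega=df$ with $f:X\to\bR/\bZ$ and $\rho$ is trivial, the above series are Laurent series in $t=e^{-s}$.

\begin{cor}\label{cor}
In this case each incidence coefficient, and the zeta function when it is defined as above, converges near $t=0$ and extends meromorphically to $|t|<1$. Each is either rational or has the unit circle as a natural boundary. The second alternative occurs for an incidence coefficient on $S^2\times S^1$.
\end{cor}

These results concern signed counts. We do not bound the total number of trajectories or the volume of the unstable manifolds, and we make no claim in dimension four or more.

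\subsection{Organisation of the paper}
Section \ref{S1} contains the algebra and the facts we quote about the Novikov complex. Section \ref{S2} bounds local linking numbers. In Section \ref{S3} we build the kneading complex and prove the results above. The letters $C$ and $c_0$ denote positive constants. They may depend on $X,\omega,V$ and on choices made once and for all, but not on the trajectories under consideration.

\section{Preliminaries}\label{S1}
In Section \ref{sRing} we single out a ring of convergent series. Section \ref{sNov} recalls the comparison between the Novikov complex and the cellular complex. Section \ref{sFus} gives the form of the fusion principle that we need.

\subsection{Convergent series}\label{sRing}
The Novikov ring $\Lambda$ consists of the series $a=\sum a_gg$, $a_g\in\bZ$, having for each $T$ only finitely many nonzero terms with $\xi(g)\le T$. A series, or a matrix of series, is \emph{positive} if $\xi>0$ on its support. Put
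\begin{align}
\|a\|_s=\sum_g|a_g|e^{-s\xi(g)},\qquad \rho_s(a)=\sum_ga_g\rho(g)e^{-s\xi(g)}.
\end{align}

\begin{defin}
Let $\cA$ be the set of $a\in\Lambda$ such that $\|a\|_s<\infty$ for all large real $s$, and such that $\rho_s(a)$ extends meromorphically to $\Re s>0$ for every finite dimensional unitary representation $\rho$.
\end{defin}

Since $\|ab\|_s\le\|a\|_s\|b\|_s$ and $\rho_s$ is multiplicative, $\cA$ is a subring. If $\sum_{\xi(g)\le T}|a_g|$ grows polynomially in $T$, then $\|a\|_s<\infty$ for all $s>0$, so that $a\in\cA$.

\begin{lem}\label{lemA}
Let $(E,d)$ be a bounded acyclic complex of finitely generated based free $\Lambda$-modules. If the entries of $d$ lie in $\cA$, then $E$ has a chain contraction with entries in $\cA$.
\end{lem}

\begin{proof}
A bounded acyclic complex of free modules has a contraction $\kappa_1$. Let $\kappa_0$ be obtained from $\kappa_1$ by deleting all terms with $\xi(g)>T$. Its entries lie in $\bZ[\pi]$. Set
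\begin{align}
B=1-(d\kappa_0+\kappa_0d)=d(\kappa_1-\kappa_0)+(\kappa_1-\kappa_0)d .
\end{align}
The first expression shows that $B$ has entries in $\cA$ and commutes with $d$. The second shows that $B$ is positive if $T$ is large. Hence $\sum_kB^k$ converges over $\Lambda$ to $(1-B)^{-1}$.

By dominated convergence, the $\|\cdot\|_s$-norms of the entries of $B$ tend to $0$ as $s\to+\infty$. So $\sum_k B^k$ also converges in $\|\cdot\|_s$ for large $s$, and its image under $\rho_s$ is $(1-\rho_s(B))^{-1}$. This is meromorphic on $\Re s>0$. Thus $(1-B)^{-1}$ has entries in $\cA$, and $\kappa=\kappa_0(1-B)^{-1}$ is the required contraction.
\end{proof}

\subsection{The Novikov complex}\label{sNov}
Assume that $V$ is transverse. Let $N_i$ be the free $\Lambda$-module on the chosen lifts of the zeros of index $i$, with $\p p=\sum_qn(p,q)q$. Its elements are the integer combinations of zeros in $\wt X$ of index $i$ with finitely many terms above each height.

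A smooth singular simplex is \emph{generic} if it and all its faces are transverse to all stable manifolds. By a \emph{Novikov chain} we mean an integer combination of singular simplices in $\wt X$, only finitely many of which reach above any given height. The stable manifolds are co-oriented by the orientations of the unstable ones. For a generic Novikov $i$-chain $\sigma$, put
\begin{align}\label{psi}
\psi(\sigma)=\sum_{x\in\wt X,\ \ind(x)=i}(\sigma\cdot W^s_x)\,x .
\end{align}
For $a\in\Lambda$, let $[a]$ be its image in the space of formal sums of conjugacy classes.

\begin{thm}\label{thmNov}
The following statements hold.
\begin{enumerate}
\item Formula \eqref{psi} defines a $\Lambda$-linear chain map to $N$.
\item For a smooth triangulation $K$ with generic simplices, $\psi$ restricts to a chain homotopy equivalence $\Lambda\otimes_{\bZ[\pi]}C_\bullet(\wt K)\to N$.
\item If the closed orbits are nondegenerate, the torsion of this equivalence in $K_1(\Lambda)/\pm\pi$ is represented by $1-a$ for a positive $a\in\Lambda$, and
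\begin{align}\label{eqSch}
\sum_{m\ge1}\frac{[a^m]}{m}=\pm\sum_c\eta_c\,c .
\end{align}
\end{enumerate}
\end{thm}

The first two statements are the basic theorem of Morse--Novikov theory; see \cite{La94,HL99,Sc02a,Sc02b}. The third is due to Sch\"utz \cite{Sc02a,Sc02b}, following Hutchings--Lee \cite{HL99} and Pajitnov \cite{Pa99}. The sign in \eqref{eqSch} depends only on the convention for torsion and will not matter. We use (3) only for the zeta function.

\subsection{A fusion principle}\label{sFus}
Let $C$ and $N$ be complexes of finitely generated based free $\Lambda$-modules in degrees $0,\dots,3$, and let $\psi:C\to N$ be a chain homotopy equivalence. Suppose given maps $\varphi:N_i\to C_i$ for $i=0,1$, and $H:N_1\to N_2$, such that
\begin{align}\label{eqH}
\p\varphi=\varphi\p,\qquad \psi\varphi=1\ \text{ on }N_0,\qquad \psi\varphi-1=\p H\ \text{ on }N_1 .
\end{align}

\begin{defin}\label{defE}
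The \emph{kneading complex} $E$ of these data is
\begin{align}
0\to C_3\xrightarrow{\ d_3\ }N_1\oplus C_2\oplus N_3\xrightarrow{\ d_2\ }N_0\oplus C_1\oplus N_2\xrightarrow{\ d_1\ }C_0\to0,
\end{align}
where
\begin{align}\label{eqd}
\begin{aligned}
d_3(c)&=(0,\ \p c,\ \psi c),\\
d_2(a,c,b)&=(-\p a,\ \varphi a+\p c,\ Ha+\psi c-\p b),\\
d_1(a,c,b)&=\varphi a+\p c .
\end{aligned}
\end{align}
\end{defin}

Note that $\p:N_2\to N_1$ does not occur in \eqref{eqd}. Neither does $\psi$ in degrees $0$ and $1$.

\begin{prop}\label{propFus}
The complex $E$ is acyclic, and its torsion is that of $\psi$ or its inverse. If $\kappa$ is any contraction of $E$ and $b\in N_2$, then the $N_1$-component of $\kappa(0,0,b)$ is $-\p b$.
\end{prop}

\begin{proof}
Let $\iota:N'\to N$ be the inclusion of the part of degree at most $1$, and let $N''=N/N'$. Extend $H$ by zero on $N_0$. Then \eqref{eqH} says that $\psi\varphi-\iota=\p H+H\p$.

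The cone of $\varphi$ is $N'_{\bullet-1}\oplus C_\bullet$ with differential $(a,c)\mapsto(-\p a,\varphi a+\p c)$, and the cone of $\iota$ is defined in the same way. Consider the chain maps
\begin{align}
\mathrm{Cone}(\varphi)\longrightarrow\mathrm{Cone}(\iota)\longrightarrow N'',\qquad (a,c)\longmapsto(a,\psi c+Ha),\qquad (a,x)\longmapsto x\bmod N' .
\end{align}
The first restricts to $\psi$ on the subcomplex $C$ and induces the identity on the quotient. By the five lemma and the additivity of torsion \cite{Mi66}, it is an equivalence with the same torsion as $\psi$. The second is onto, and its kernel is the cone of the identity of $N'$. It is therefore an equivalence with trivial torsion. The complex $E$ is the cone of the composite, shifted by one degree. This proves the first assertion.

Since $(0,0,b)$ is a cycle, $(a,c,b')=\kappa(0,0,b)$ satisfies $d_2(a,c,b')=(0,0,b)$. Thus $\p c=-\varphi a$ and $b=Ha+\psi c-\p b'$. By \eqref{eqH},
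\[
\p b=\p Ha+\psi\p c=(\psi\varphi a-a)-\psi\varphi a=-a .\qedhere
\]
\end{proof}

\section{Linking of separatrices}\label{S2}
From now on $\dim X=3$ and $V$ is transverse. Section \ref{sBlock} sets up coordinates near the zeros. Sections \ref{sSaddle} and \ref{sBox} bound linking numbers near a saddle and in a flow box. Section \ref{sCount} adds up these local bounds.

Let
\begin{align}
\cU=\bigcup_{\ind(q)=1}W^u_q,\qquad \cS=\bigcup_{\ind(p)=2}W^s_p .
\end{align}
Each is a finite union of immersed lines in $X$. By transversality, a nonconstant trajectory in $\cU$ can converge in positive time only to a sink, and one in $\cS$ can converge in negative time only to a source. In particular $\cU\cap\cS=\varnothing$.

\subsection{Blocks}\label{sBlock}
Let $z$ be a zero of index $1$ or $2$. The linearisation of $V$ at $z$ is self-adjoint, hence diagonalisable over $\bR$. Choose smooth coordinates $(u,y)\in\bR\times\bR^2$ that diagonalise it, and in which the two local invariant manifolds are the \emph{axis} $\{y=0\}$ and the plane $\{u=0\}$.

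The $u$-component of $V$ is $u$ times a function that does not vanish at $z$. Dividing $V$ by this function does not change its unoriented orbits, and gives the system
\begin{align}\label{eqloc}
\dot u=u,\qquad \dot y=-G(u,y).
\end{align}
Here $G(u,0)=0$ and $\p_yG(0,0)=S=\mathrm{diag}(s_1,s_2)$ with $0<s_1\le s_2$. For small $\e>0$, define the \emph{blocks}
\begin{align}
Q_z=\{|u|\le\e,\ |y|\le\e\}\subset Q_z^+=\{|u|\le2\e,\ |y|\le2\e\}.
\end{align}
There is $\mu>0$ such that on $Q_z^+$,
\begin{align}\label{eqG}
\langle G(u,y),y\rangle\ge\mu|y|^2,\qquad |\p_yG(u,y)-S|\le C(|u|+|y|).
\end{align}
The boundary of a block consists of two \emph{lids}, where $|u|$ is maximal, and a \emph{side}, where $|y|$ is maximal. All three are transverse to $V$.

The sets $\cU$ and $\cS$ meet the plane $\{u=0\}$ at most in $z$. Hence a maximal segment of $\cU$ or $\cS$ in a block is either the axis, or a graph $y=y(u)$ over an interval not containing $0$. Such a graph joins the side to a lid, and $|y|$ decreases as $|u|$ increases. The axis lies in $\cU$ if $\ind(z)=1$, and in $\cS$ if $\ind(z)=2$.

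If $z$ is a sink or a source, let $Q_z=Q_z^+$ be a small closed ball around $z$, contained in its basin, with boundary transverse to $V$. We take all the $Q_z^+$ pairwise disjoint.

\subsection{Linking near a saddle}\label{sSaddle}
By the \emph{turning} of a path in $\bR^2\setminus\{0\}$ we mean the net change of its argument.

\begin{lem}\label{lemTurn}
Let $y_1(u)$, $y_2(u)$ be distinct orbit segments of \eqref{eqloc} in $Q_z^+$, defined over the same compact interval not containing $0$. Then the turning of $y_1-y_2$ is at most $C$ in absolute value.
\end{lem}

\begin{proof}
Use $\tau=\log|u|\in[\tau_0,\tau_1]$ as parameter. By \eqref{eqloc} and \eqref{eqG},
\begin{align}\label{eqdecay}
|u|\le2\e e^{\tau-\tau_1},\qquad |y_i|\le2\e e^{-\mu(\tau-\tau_0)} .
\end{align}
The difference $w=y_1-y_2$ never vanishes. It satisfies $\dot w=-(S+Z(\tau))w$, where $|Z|\le C(|u|+|y_1|+|y_2|)$ by \eqref{eqG} and the mean value formula. By \eqref{eqdecay}, $\int|Z|\,d\tau\le C$, whatever the length of the interval. The argument $\theta$ of $w$ obeys
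\begin{align}
\dot\theta=-\frac{s_2-s_1}{2}\sin2\theta+e(\tau),\qquad |e|\le|Z| .
\end{align}
Put $\chi_\pm(\theta)=\int_0^\theta\max(\pm\sin2\vartheta,0)\,d\vartheta$. Then
\begin{align}
\frac{d}{d\tau}\chi_+(\theta)\le|e|,\qquad \frac{d}{d\tau}\chi_-(\theta)\ge-|e| .
\end{align}
Both $\chi_+$ and $\chi_-$ differ from the same positive multiple of $\theta$ by a bounded function. Integrating the two inequalities bounds $\theta(\tau_1)-\theta(\tau_0)$ from above and from below.
\end{proof}

\begin{re}
This is where it matters that $V$ is a gradient. If $S$ had non-real eigenvalues, the turning would grow linearly with $\tau_1-\tau_0$, on which we have no bound.
\end{re}

A \emph{crossing} of $Q_z$ is a maximal segment of $\cU$ in $Q_z$ that meets its interior. A \emph{pass} through $Q_z^+$ is a maximal segment of $\cS$ in $Q_z^+$. A \emph{helix} is a path in the side of $Q_z$ along which $u$ and $\arg y$ are affine functions of the parameter, with $u$ nonconstant and $\arg y$ changing by at most a half turn.

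\begin{prop}\label{propSaddle}
Let $a$ be a crossing of $Q_z$, where $\ind(z)\in\{1,2\}$. There is a path $a'$ in $\p Q_z\setminus\cS$ with the same endpoints as $a$, made of one helix and at most two straight segments in the lids, with the following property. For every $2$-chain $P$ in $Q_z$ with $\p P=a'-a$, and every pass $r$ through $Q_z^+$,
\begin{align}
|P\cdot r|\le C .
\end{align}
\end{prop}

\begin{proof}
Suppose first that $a$ is not the axis. One endpoint lies in the interior of a lid, and the other lies on the side, off the lids. Join the first by a segment, and the second by a helix, to a point on the rim of that lid. For different rim points these paths meet only at the endpoints of $a$. Since $\cS\cap\p Q_z$ is countable, some rim point gives a path $a'$ that avoids $\cS$. If $a$ is the axis, use two radial segments and a helix with constant $y$, chosen in the same way.

If $r$ is the axis, put $y_r\equiv0$. Otherwise, by the symmetry $u\mapsto-u$, we may assume that $r$ is a graph $y_r(u)$ over $[u_0,2\e]$, with $u_0>0$ and $|y_r(u_0)|=2\e$. Extend $y_r$ by the constant $y_r(u_0)$ for $u<u_0$. The added part of the graph does not meet $Q_z$, and $|y_r|$ is a monotone function of $u$. In both cases the homeomorphism $(u,y)\mapsto(u,y-y_r(u))$ carries the whole graph to the axis. So $P\cdot r$ is, up to sign, the winding number of $y-y_r(u)$ along $\p P$. We bound the turning of this vector along each part of $\p P$.

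\emph{The crossing $a$.} If $r$ is the axis, then $a$ is not, and Lemma \ref{lemTurn} applies. Otherwise, as $u$ is monotone on $a$, we split $a$ at $u=u_0$. Where $u\ge u_0$, Lemma \ref{lemTurn} applies. Where $u\le u_0$, the vector $y-y_r(u_0)$ stays in a fixed open half-plane, because $|y|<|y_r(u_0)|$.

\emph{A segment in a lid.} Here $y_r(u)$ is constant, so the turning is less than a half turn.

\emph{The helix.} Since $u$ is monotone on it, it splits into a part where $|y_r|\le|y|$ and a part where $|y_r|\ge|y|$. On the first, $y-y_r$ is within a right angle of $y$, which turns by at most a half turn. On the second, $y-y_r$ is within a right angle of $-y_r$. The turning of $y_r$ is bounded by Lemma \ref{lemTurn}, applied to $r$ and the axis.
\end{proof}

\subsection{Linking in a flow box}\label{sBox}
A \emph{flow box} is an embedded cylinder $\Phi\simeq I\times\mathbb D$, with $I$ a compact interval and $\mathbb D$ a closed disc, in which $V$ is the unit vector field of $I$. A \emph{pass} through $\Phi$ is a segment $I\times\{y\}$ contained in $\cS$.

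\begin{defin}
An arc is \emph{$L$-tame} if it is a piece of a trajectory, or if it is a smooth immersed arc whose length and curvature are at most $L$ and whose angle with the line $\bR V$ is everywhere at least $1/L$.
\end{defin}

\begin{prop}\label{propBox}
Given $\Phi$ and $L$, there is $C$ with the following property. If $P$ is a $2$-chain in the interior of $\Phi$ whose boundary avoids $\cS$ and is a sum of $k$ $L$-tame arcs, then $|P\cdot r|\le Ck$ for every pass $r$ through $\Phi$.
\end{prop}

\begin{proof}
Let $r=I\times\{y_r\}$. Up to sign, $P\cdot r$ is the winding number about $y_r$ of the projection of $\p P$ to $\mathbb D$. A piece of trajectory projects to a point. Any other $L$-tame arc, parametrised by arc length, projects to a plane curve with speed bounded below and acceleration bounded above. This curve splits into boundedly many arcs, each of which is a graph over some line. Such a graph meets the perpendicular to that line through $y_r$ at most once. It therefore turns about $y_r$ by at most one full turn.
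\end{proof}

\subsection{Counting passes}\label{sCount}
Fix finitely many flow boxes. By a \emph{box} we mean one of these, or a block $Q_z^+$ with $\ind(z)\in\{1,2\}$. For a lift $\wt\Phi$ of a box to $\wt X$, let $h(\wt\Phi)$ be the maximum of $h$ on it.

\begin{prop}\label{propCount}
Let $P$ be a $2$-chain in $\wt\Phi$ whose boundary avoids the preimage of $\cS$. Suppose that $P$ lies in the interior of a flow box, or in the smaller block $Q_z$, and that $|P\cdot r|\le k$ for all passes $r$. Then $P\cdot W^s_p=0$ if $h(p)>h(\wt\Phi)$, and for $T\ge0$,
\begin{align}\label{eqCount}
\sum_{h(p)\ge h(\wt\Phi)-T}|P\cdot W^s_p|\le Ck(1+T).
\end{align}
Here $p$ ranges over all zeros of index $2$ in $\wt X$.
\end{prop}

\begin{proof}
The first claim holds because $h\ge h(p)$ on $W^s_p$.

Each pass $r$ through the box in $X$ has a unique lift to $\wt\Phi$. This lift lies on $W^s_p$ for a unique $p\in\wt X$, and $P\cdot W^s_p$ is the sum of the numbers $P\cdot r$ over the passes belonging to $p$. If $h(p)\ge h(\wt\Phi)-T$, then $h-h(p)\le T$ along $r$. So the passes that contribute to \eqref{eqCount} lie in the initial parts of the finitely many branches of $\cS$ along which the height rises by at most $T$.

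Distinct passes through one box are disjoint. The height varies by at least $c_0$ along any pass through a flow box, and along any pass through $Q_z^+$ that meets $Q_z$. Hence at most $C(1+T)$ passes contribute.
\end{proof}

\section{Convergence of the Novikov complex}\label{S3}
Sections \ref{sCell} and \ref{sApprox} produce the data needed in Definition \ref{defE}. Theorem \ref{thm1} is proved in Section \ref{sMain}, Theorem \ref{thm2} in Section \ref{sZeta}, and Corollary \ref{cor} in Section \ref{sEx}.

\subsection{A cell decomposition}\label{sCell}
Choose small closed balls $B_z$ around the zeros, with $B_z$ in the interior of $Q_z$. Let $X_0$ be the complement of their interiors. Fix finitely many flow boxes whose interiors cover $X_0$. Choose $\delta>0$ so small that the following hold for every $x$ in a neighbourhood of $X_0$.
\begin{itemize}
\item The ball $B(x,5\delta)$ is convex and lies in the interior of one of the flow boxes.
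\item Any point within distance $\delta$ of $x$ can be joined to $x$ by two geodesic segments in $B(x,3\delta)$, each making an angle of at least $45^\circ$ with $\bR V$. The intermediate point may be chosen freely in some open set.
\end{itemize}
For the second property, take the intermediate point at distance about $2\delta$ from $x$, in a direction orthogonal to $V(x)$.

Triangulate $X_0$ smoothly by simplices of diameter less than $\delta$, and extend the triangulation to $X$. Move it, together with $X_0$ and the $B_z$, by a generic diffeomorphism close to the identity. Then all simplices are generic. Moreover the edges in $X_0$ are nowhere tangent to $V$, because tangency of a curve to $V$ has codimension two.

Let $K$ be the cell complex consisting of the simplices in $X_0$ and the $3$-cells $B_z$. Put
\begin{align}
C=\Lambda\otimes_{\bZ[\pi]}C_\bullet(\wt K).
\end{align}
Subdivision is a simple homotopy equivalence, so Theorem \ref{thmNov} applies to $\psi:C\to N$. Every cell of $K$ of dimension at most $2$ lies in the interior of a flow box, and every edge avoids $\cS$.

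\subsection{Cellular approximation of the unstable curves}\label{sApprox}
For each sink $x$, choose a vertex $\varphi(x)$ of $\wt K$ in the lift of $Q_x$ containing $x$. This defines $\varphi:N_0\to C_0$, and $\psi\varphi=1$ on $N_0$. We now define $\varphi(q)$ and $H(q)$ for a zero $q$ of index $1$. We use the same notation for subsets of $X$ and their lifts, and we do not distinguish a path from its subdivisions.

\smallskip
\emph{Step 1: cutting $W^u_q$ into pieces.} The curve $W^u_q$ consists of the axis of $Q_q$ and two half-trajectories. These do not enter the ball around a source, and they leave every block of index $1$ or $2$ that they enter.

If a half-trajectory reaches the ball $Q_x$ around a sink, stop it there. Continue it to the vertex $\varphi(x)$ by a path in $Q_x\cap X_0$ made of finitely many smooth arcs, each of diameter less than $\delta$ and nowhere tangent to $V$. Let $\alpha(q)$ be the resulting curve, oriented as $W^u_q$.

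After a crossing, a trajectory must leave $Q_z^+$ before the next crossing begins. So consecutive crossings are separated by a time bounded below. Outside the interiors of the $Q_z$, the function $-\omega(V)$ is bounded below by a positive constant. Cut the trajectory between crossings into segments whose duration is bounded below and whose diameter is less than $\delta$. Each half of $\alpha(q)$ is now a finite or infinite sequence of \emph{pieces} $a_1,a_2,\dots$, and
\begin{align}\label{eqdepth}
h\le h(q)-c_0k+C\qquad\text{on }a_k .
\end{align}
We count the axis of $Q_q$ as the piece $a_0$.

Thus $\alpha(q)$ is a Novikov $1$-chain. It meets the stable manifolds of the zeros of positive index only at $q$, and there transversally. So it is generic, and
\begin{align}\label{eqalpha}
\psi\alpha(q)=q .
\end{align}
By construction, $\p\alpha(q)=\varphi(w)$ for some $w\in N_0$. Applying $\psi$ and \eqref{eqalpha} gives $w=\p q$.

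\smallskip
\emph{Step 2: going around the saddles.} Replace each piece $a$ that is a crossing by the path $a'$ of Proposition \ref{propSaddle}. Choose a $2$-chain $P_a$ in the block with $\p P_a=a'-a$. Cut $a'$ into boundedly many arcs of diameter less than $\delta$. These arcs have bounded curvature and lie in compact surfaces transverse to $V$.

We obtain a chain $\alpha'(q)$ which is a sum of arcs $b$ in $X_0\setminus\cS$ of diameter less than $\delta$. There are boundedly many for each piece, and all are $L$-tame for one fixed $L$. Enlarge $L$ so that the edges of $K$, and the geodesic segments of Section \ref{sCell}, are $L$-tame too.

\smallskip
\emph{Step 3: pushing into the $1$-skeleton.} For each endpoint $x$ of an arc $b$, choose a vertex $v_x$ of a simplex containing $x$. Join $x$ to $v_x$ by a path $\ell_x$ made of two geodesic segments as in Section \ref{sCell}. Since $x,v_x\notin\cS$, almost every choice of the intermediate point makes $\ell_x$ avoid $\cS$. If $x$ is a terminal point of $\alpha(q)$, take $v_x=x$ and $\ell_x$ constant.

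Let $b$ run from $x$ to $x'$. The union of the closed simplices meeting $b$ is connected. So it contains a simple edge path $\varphi_b$ from $v_x$ to $v_{x'}$, and the number of edges of $\varphi_b$ is bounded. The loop $\ell_x+\varphi_b-\ell_{x'}-b$ lies in $B(x,5\delta)$. Choose a $2$-chain $P_b$ in this ball with that loop as boundary.

Set
\begin{align}
\varphi(q)=\sum_b\varphi_b,\qquad P(q)=\sum_aP_a+\sum_bP_b .
\end{align}
By \eqref{eqdepth} these are Novikov chains. The paths $\ell_x$ cancel in pairs, so
\begin{align}\label{eqP}
\p P(q)=\varphi(q)-\alpha(q).
\end{align}
In particular $\p\varphi(q)=\p\alpha(q)=\varphi(\p q)$.

The right-hand side of \eqref{eqP} is generic. So a small homotopy fixing the boundary makes $P(q)$ generic, and we define
\begin{align}
H(q)=\psi P(q)\in N_2 .
\end{align}
By \eqref{eqalpha}, \eqref{eqP} and Theorem \ref{thmNov}(1), $\p H(q)=\psi\varphi(q)-q$. Hence \eqref{eqH} holds.

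If $p\in\wt X$ has index $2$, each branch of $W^s_p$ either tends to a source or has height tending to $+\infty$. Thus $W^s_p$ is a properly embedded line in the complement of the sources, which contains $P(q)$. The homotopy therefore does not change the intersection number with $W^s_p$. Since the boundaries of all the $P_a$ and $P_b$ avoid $\cS$, the coefficient of $p$ in $H(q)$ is the finite sum
\begin{align}\label{eqHsum}
\sum_aP_a\cdot W^s_p+\sum_bP_b\cdot W^s_p .
\end{align}

\subsection{Proof of the main result}\label{sMain}
Let $E$ be the kneading complex of $(\psi,\varphi,H)$.

\begin{proof}[Proof of Proposition \ref{propE}]
Acyclicity and property (2) follow from Proposition \ref{propFus}. For property (1), we go through the maps occurring in \eqref{eqd}.

The following have entries in $\bZ[\pi]$:
\begin{itemize}
\item the boundary of $C$, and $\varphi$ on $N_0$;
\item $\psi$ on $C_3$, since a $3$-cell contains finitely many sources;
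\item $\p:N_1\to N_0$ and $\p:N_3\to N_2$, since only two trajectories leave a zero of index $1$ and only two arrive at a zero of index $2$.
\end{itemize}

By \eqref{eqdepth}, at most $C(1+T)$ edges of $\varphi(q)$, counted with multiplicity, reach above the height $h(q)-T$. So the entries of $\varphi$ on $N_1$ grow at most linearly.

A $2$-cell of $K$ lies in a flow box and is bounded by three $L$-tame arcs avoiding $\cS$. By Propositions \ref{propBox} and \ref{propCount}, the entries of $\psi$ on $C_2$ grow at most linearly.

Finally, by Propositions \ref{propSaddle} and \ref{propBox}, every $P_a$ and $P_b$ has intersection number at most $C$ in absolute value with every pass through its box. The piece $a_k$ gives rise to boundedly many of these chains. By \eqref{eqdepth}, their boxes satisfy $h(\wt\Phi)\le h(q)-c_0k+C$. Consider the zeros $p$ of index $2$ with $h(p)\ge h(q)-T$. By Proposition \ref{propCount}, only $C(1+T)$ pieces contribute to the sums \eqref{eqHsum} for these $p$, and each piece contributes at most $C(1+T)$ in total. So the entries of $H$ grow at most quadratically.
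\end{proof}

In the notation of Section \ref{sRing}, Theorem \ref{thm1} reads as follows.

\begin{thm}
If $\dim X=3$ and $V$ is transverse, every incidence coefficient $n(p,q)$ belongs to $\cA$.
\end{thm}

\begin{proof}
If $\ind(p)$ is $1$ or $3$, then $n(p,q)\in\bZ[\pi]$. Suppose that $\ind(p)=2$. By Proposition \ref{propE}(1), the entries of $d$ lie in $\cA$. By Lemma \ref{lemA}, $E$ has a contraction $\kappa$ with entries in $\cA$. By Proposition \ref{propE}(2), $-n(p,q)$ is one of these entries.
\end{proof}

\subsection{The zeta function}\label{sZeta}
\begin{proof}[Proof of Theorem \ref{thm2}]
Take a contraction $\kappa$ of $E$ with entries in $\cA$. The torsion of $E$ is represented by the matrix $M$ of
\[
d+\kappa:E_{\mathrm{odd}}\to E_{\mathrm{even}} .
\]
Since $(d+\kappa)^2=1+\kappa^2$ and $\kappa$ is nilpotent, both $M$ and $M^{-1}$ have entries in $\cA$.

Allow real coefficients in $\Lambda$, and let $a\mapsto\dot a$ be the derivation $\sum a_gg\mapsto\sum\xi(g)a_gg$. For an invertible matrix $A$, put
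\begin{align}
\cL(A)=\big[\Tr(\dot AA^{-1})\big].
\end{align}
Because $[ab]=[ba]$, the map $\cL$ is a homomorphism on $K_1(\Lambda)$. We have $\cL(\pm g)=\xi(g)[1]$. If $a$ is positive, then $\cL(1-a)$ is obtained from $-\sum_m[a^m]/m$ by multiplying each class $c$ by $\xi(c)$. By Proposition \ref{propFus} and Theorem \ref{thmNov}(3), there is therefore $\beta\in\bR$ such that
\begin{align}\label{eqlog}
\sum_c\xi(c)\eta_c\,c=\pm\cL(M)+\beta[1].
\end{align}

The entries of $\dot M$ and $M^{-1}$ have finite $\|\cdot\|_s$-norm for large $s$. So $\sum_c\xi(c)|\eta_c|e^{-s\xi(c)}<\infty$ for large $s$. The numbers $\xi(c)$ with $\eta_c\ne0$ are bounded away from zero, by \eqref{eqSch}. This gives the first assertion.

Now replace each class $c$ in \eqref{eqlog} by $\Tr[\rho(c)]e^{-s\xi(c)}$. The left-hand side becomes $-\zeta_\rho'/\zeta_\rho$, and $\cL(M)$ becomes minus the logarithmic derivative of $\det\rho_s(M)$. Hence, for large $\Re s$ and some constant $C_\rho\neq0$,
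\begin{align}\label{eqknead}
\zeta_\rho(s)=C_\rho\,e^{-r\beta s}\,\big(\det\rho_s(M)\big)^{\pm1}.
\end{align}
The right-hand side is meromorphic on $\Re s>0$.
\end{proof}

\subsection{The unit circle}\label{sEx}
\begin{proof}[Proof of Corollary \ref{cor}]
The incidence coefficients are series in $t$ with integer coefficients. So is the zeta function, by \eqref{eqSch}. By Theorems \ref{thm1} and \ref{thm2}, they converge near $t=0$. Their continuations to $\Re s>0$ are periodic in $s$, and so define meromorphic functions on $|t|<1$.

P\'olya's theorem \cite{Po28} states that a power series with integer coefficients is rational if it extends meromorphically to a simply connected domain containing $0$ whose conformal radius at $0$ exceeds $1$. The union of the unit disc with a small disc centred on the unit circle is such a domain. This proves the dichotomy. The last assertion follows from the next proposition, applied to a sequence that is not eventually periodic.
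\end{proof}

\begin{prop}
For every sequence $(i_k)_{k\ge1}$ in $\{0,1\}$, there are a Morse map $S^2\times S^1\to\bR/\bZ$ and a transverse gradient having $\pm\sum_{k\ge1}i_kt^k$ as an incidence coefficient.
\end{prop}

\begin{proof}
Let $F$ be Smale's horseshoe diffeomorphism of $S^2$. It preserves orientation, and maps into its own interior a disc $\Delta$ formed by a square with a left and a right cap. On two vertical strips $\Sigma_0$ (left) and $\Sigma_1$ (right) of the square, $F$ is affine and preserves the horizontal direction. The rest of $\Delta$ is mapped into the caps, and the caps are mapped into the left cap. There is a vertical segment across $\Sigma_0$ whose points $z$ satisfy $F^k(z)\in\Sigma_{i_k}$ for all $k\ge1$.

Choose a horizontal segment $J_1$ in the interior of $\Delta$, below $F(\Delta)$, running from a point $z_-$ of the left cap to such a point $z_+$. Choose a vertical segment $J_2$ between $\Sigma_0$ and $\Sigma_1$, above $J_1$, which crosses all of $F(\Delta)$ and has its endpoints in $\Delta\setminus F(\Delta)$. Let $U_1,U_2\subset\Delta$ be thin disjoint discs around $J_1,J_2$, with $U_1\cap F(\Delta)=\varnothing$ and $U_2$ between the strips.

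Start from the downward flow on $S^2\times[0,1]$. In each $U_j\times[0,1]$, insert a standard cancelling pair $p_j,q_j$ of indices $2,1$, joined by one transverse trajectory \cite[Section 8]{Mi65}. The descending manifolds of such a pair meet the bottom in an arc whose endpoints belong to $q_j$. The ascending manifolds meet the top in an arc whose endpoints belong to $p_j$. Conjugating by diffeomorphisms of the $U_j$, arrange that the descending arc of the first pair is $J_1$ and that the ascending arc of the second is $J_2$. Glue the bottom to the top by $F$. Since $F$ is isotopic to the identity, this gives $S^2\times S^1$, with a circle valued Morse map and a gradient.

A trajectory leaving a zero reaches the top only in $F(\Delta)$. So it never meets the top in $U_1$ or at an endpoint of $J_2$. After passing through $U_2$, it stays in the caps. The orbits of $z_\pm$ avoid $U_2$. Hence, apart from the two short trajectories from $p_j$ to $q_j$, all connections go from $p_1$ to $q_2$. They correspond to the points of $F^k(J_1)\cap J_2$ for $k\ge1$. At these points $F^k(J_1)$ is horizontal, so the gradient is transverse.

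The path $F^k(J_1)$ lies in $F(\Delta)$. It starts in the left cap and ends in $\Sigma_{i_k}$. Its intersection number with $J_2$ is therefore $\pm i_k$, with a sign independent of $k$.
\end{proof}

\end{document}
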